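# The Möbius function and the primes against polynomials in the digits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Möbius function is orthogonal to every polynomial phase of bounded degree in the digits of an integer. The bound is uniform in the polynomial and saves any power of the logarithm. This settles the bounded-degree case of Kalai's conjecture on low-degree polynomials, which was open for quadratics. We also prove the corresponding prime number theorem, and both results hold in several bases at once. In particular, the digit sums of primes in any number of pairwise multiplicatively independent bases are jointly equidistributed in residue classes. This was known for at most two coprime bases.

## 1. Introduction

Write $\mathbf d_q(n)=(d_0,d_1,\dots)$ for the base-$q$ digits of $n$, and $s_q(n)$ for their sum. Put $e(x)=e^{2\pi ix}$ and $L=\log N$.

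### Previous results

**Polynomials in the digits.** Kalai's conjecture [10, Conjecture 1.7] says that, on the $\ell$-bit integers, $\mu$ has correlation $o(1)$ with every Boolean function represented by a polynomial over $\mathbb Z/p\mathbb Z$ of degree $(\log \ell)^{O(1)}$.

Bourgain [1], following Green [4], proved this for linear polynomials over $\mathbb F_2$. In higher degree only special families were known:

- the Rudin–Shapiro polynomial (Tao, see [10], and Mauduit–Rivat [18]);
- other polynomials built from neighbouring digits (Hanna [5], Konieczny [12]);
- automatic sequences (Müllner [20]);
- the determinant, and polynomials computed with at most $c\ell$ multiplication gates for a small $c>0$ (Kalai–Kumar–Volk [10]).

The case of an arbitrary quadratic polynomial was open.

**Primes in several bases.** Kim [11] proved that the digit sums of integers in pairwise coprime bases are jointly equidistributed in residue classes, with a power saving. Mauduit and Rivat [17] treated primes in one base. Drmota, Mauduit and Rivat [2] treated primes in two coprime bases. To my knowledge there was no such result for three or more general bases, or for the pair $2,10$.

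### New results

Let $c_r(n)=\sum_{b \bmod r,\,(b,r)=1}e(bn/r)$ be the Ramanujan sum. The usual major arc approximation to the von Mangoldt function is
$$\Lambda_R(n)=\sum_{r\le R}\frac{\mu(r)}{\varphi(r)}c_r(n).$$

**Theorem 1.** *Fix $k,t\ge1$, bases $q_1,\dots,q_t\ge2$, and $A>0$. Let $B$ be fixed and sufficiently large in terms of these. Uniformly over real polynomials $Q_1,\dots,Q_t$ of degree at most $k$, in any number of variables, the function*
$$f(n)=e\big(Q_1(\mathbf d_{q_1}(n))+\dots+Q_t(\mathbf d_{q_t}(n))\big)$$
*satisfies*
$$\sum_{n\le N}\mu(n)f(n)\ll NL^{-A},\qquad \sum_{n\le N}\big(\Lambda(n)-\Lambda_{L^B}(n)\big)f(n)\ll NL^{-A}.\tag{1}$$

Any function of $Q\bmod p$ is a linear combination of the phases $e(jQ/p)$. So Theorem 1 proves Kalai's conjecture for every fixed degree and every $p$.

The next theorem says that no bounded-degree polynomial over $\mathbb F_2$ distinguishes primes from odd numbers.

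**Theorem 2.** *Uniformly over polynomials $Q$ over $\mathbb F_2$ of degree at most $k$,*
$$\sum_{n\le N}\Lambda(n)(-1)^{Q(\mathbf d_2(n))}=2\sum_{\substack{n\le N\\ n\text{ odd}}}(-1)^{Q(\mathbf d_2(n))}+O_{k,A}(NL^{-A}).$$

**Theorem 3.** *Let $q_1,\dots,q_t\ge2$ be pairwise multiplicatively independent. Fix real $\alpha_1,\dots,\alpha_t$ with $(q_i-1)\alpha_i\notin\mathbb Z$ for at least one $i$. Then for every $A$, uniformly in $\theta\in\mathbb R$,*
$$\sum_{n\le N}\Lambda(n)\,e\Big(\theta n+\sum_i\alpha_is_{q_i}(n)\Big)\ll NL^{-A}.$$
*Consequently, for fixed moduli $m_i$ with $(m_i,q_i-1)=1$ and any residues $a_i$,*
$$\#\{p\le N: s_{q_i}(p)\equiv a_i \ (\mathrm{mod}\ m_i)\text{ for all }i\}=\frac{\pi(N)}{m_1\cdots m_t}+O(NL^{-A}).$$

**Theorem 4.** *The estimates (1) also hold, for every $A$ and all sufficiently large fixed $B$, when $f$ is a fixed finite product of automatic sequences in arbitrary bases.*

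The constants are ineffective. In the cases covered by [1, 2, 17, 18], those papers have better error terms. Kalai's conjecture for polylogarithmic degree remains open.

### Method and inputs

The starting point is the digit-cutting argument of Drmota, Müllner and Spiegelhofer [3], which builds on [22]. To remove a set of digits from a sum over multiples $ab$, they apply van der Corput's inequality with exactly those shifts $h$ for which $ah$ has zeros in and near that set. Repeating this leads to a Gowers norm of the digits that remain.

We use such shifts inside a bilinear sum $\sum_a|\sum_b\mu(b)f(ab)|$, and we cut away all of $f$. What remains is a box norm of $\mu$ along sparse sets that depend on $a$. As $a$ varies, sums of boundedly many of these sets have polylogarithmic density. A concatenation argument then bounds the box norm by an ordinary Gowers norm of $\mu$. No Fourier information about $f$ is needed.

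The one deep input is Leng's theorem [15, Theorem 6], which rests on the Leng–Sah–Sawhney inverse theorem [16]. We use it in the form recorded in [24, Lemma 5.1] and [9, Proposition 4.1].

**Theorem L.** *For all $s\ge2$ and $A>0$ we have $\|\mu\|_{U^s[Y]}\ll_{s,A}(\log Y)^{-A}$. Equivalently, for all such $s,A$ and $Y\ge2$,*
$$\sum_{n\in\mathbb Z,\ h\in\mathbb Z^s}\ \prod_{\omega\in\{0,1\}^s}(\mu1_{[1,Y]})(n+\omega\cdot h)\ll_{s,A}Y^{s+1}(\log Y)^{-A}.$$

We also use the Siegel–Walfisz theorem for $\mu$, the divisor bound $\sum_{n\le N}\tau(n)^j\ll_j NL^{2^j-1}$, and the large sieve in the following form. If each arc of length $1/M$ in $\mathbb T=\mathbb R/\mathbb Z$ contains $O(1)$ of the points $\xi_i$, then
$$\sum_i\Big|\sum_{0\le n<M}a_ne(n\xi_i)\Big|^2\ll M\sum_n|a_n|^2.\tag{2}$$

Throughout, $N$ is a large integer and $\|\cdot\|$ is the distance to the nearest integer. A function is *1-bounded* if its modulus is at most $1$. Implied constants may depend on $k$, $t$, the bases, and the fixed exponents $A,A',B$.

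## 2. A general theorem

Given $k$ and $t$, fix
$$T=2^{t(k+1)},\qquad \eta=\frac1{8T},\qquad m=\frac{96k}{\eta},\qquad \kappa=\frac2\eta,\qquad U=\lceil N^\eta\rceil .$$

For a base $q$, define $\ell$ by $q^{\ell-1}\le N<q^\ell$. For a digit position $j\in[0,\ell)$:

- its *depth* is $\operatorname{dep}(j)=\min(j+1,\ell-j)$;
- its *level* is $\lfloor m\log_2\operatorname{dep}(j)\rfloor$;
- its *colour* is its level modulo $m$.

For $I\subset\mathbb Z/m\mathbb Z$, let $S_I$ be the set of positions with colour in $I$.

A *cylinder function in base $q$* is a product $\prod_{|I|=k}f_I$, where $f_I$ is any 1-bounded function of the digits in the positions $S_I$. Let $\mathcal F$ be the class of functions
$$f=1_{[1,x]}\,f^{(1)}\cdots f^{(t)}$$
on $\mathbb Z$, where $1\le x\le N$ and $f^{(i)}$ is a cylinder function in base $q_i$.

**Theorem 5.** *For every $A$ and all sufficiently large fixed $B$, the estimates (1) hold uniformly for $f\in\mathcal F$.*

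*Deduction of Theorem 1.* Digits in positions $\ge\ell$ vanish. Each monomial involves at most $k$ colours, so it can be assigned to a set $I$ of size $k$ containing them. Hence $e(Q_i(\mathbf d_{q_i}(n)))$ is a cylinder function. This way of splitting a polynomial goes back to Håstad and Goldmann [6]. ∎

*Deduction of Theorem 4.* Take $k=1$. We may assume that each automaton reads from the most significant digit and ignores leading zeros. The positions split into $O(\log L)$ intervals, each lying in one level.

Prescribe the state of the automaton at the ends of all these intervals. The indicator function of the integers that produce these states is a cylinder function. So $f1_{[1,N]}$ is a linear combination of $L^{O(1)}$ members of $\mathcal F$, with bounded coefficients. The exponent does not depend on $A$, so it suffices to apply Theorem 5 with a larger $A$. ∎

For a set $J$ of positions, put
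$$\mathcal D_J=\Big\{\sum_{j\in J}x_jq^j:0\le x_j<q\Big\}.$$

**Lemma 6 (carries).** *Let $w\ge1$ be an integer, $S\subset[0,\ell)$ and $J\subset[0,\ell-w)$. Suppose $|j-u|>w$ for all $j\in J$ and $u\in S$. Let $F$ be $1_{[1,x]}$ times a function of the digits in $S$, where $1\le x\le N$. Then there is $E\subset[-N,2N]$ with $|E|\ll NL2^{-w}$ such that*
$$F(n+h)=F(n)\qquad\text{for all } n\in\mathbb Z\setminus E,\ h\in\mathcal D_J-\mathcal D_J.$$

*Proof.* We have $|h|<q^{\ell-w}\le N$, so both sides vanish for $n\notin[-N,2N]$. The cutoff can change only when $n$ is within $q^{\ell-w}$ of $0$ or $x$.

For $u\in S$, write $h=h_0+h_1$ with $|h_0|<q^{u-w}$ and $q^{u+1}\mid h_1$. The digit $\lfloor n/q^u\rfloor\bmod q$ can change only if $u>w$ and $n$ is within $q^{u-w}$ of a multiple of $q^u$. Each of these $O(L)$ conditions excludes $O(Nq^{-w})$ integers. ∎

## 3. Box norms

Let $G=\mathbb Z/P\mathbb Z$. All measures are probability measures, and $\mathsf u$ is the uniform measure on $G$. For a function $g$ and a measure $\sigma$, write
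$$\hat g(\theta)=\mathbb E_xg(x)e(-x\theta),\qquad \hat\sigma(\theta)=\sum_h\sigma(h)e(h\theta)\qquad(\theta\in\hat G=P^{-1}\mathbb Z/\mathbb Z).$$
The second formula also defines $\hat\sigma$ on $\mathbb T$ when $\sigma$ is a measure on $\mathbb Z$.

Let $\mathcal C$ denote complex conjugation. For a tuple of measures $\boldsymbol\sigma=(\sigma_1,\dots,\sigma_d)$, put
$$\square_{\boldsymbol\sigma}(g)=\mathbb E_{x\in G}\ \mathbb E_{h_j^0,h_j^1\sim\sigma_j}\prod_{\omega\in\{0,1\}^d}\mathcal C^{|\omega|}g\Big(x+\sum_jh_j^{\omega_j}\Big),$$
with all variables independent. This is symmetric in the measures, and it is nonnegative for $d\ge1$. If $\mathsf u^s$ is the tuple of $s$ copies of $\mathsf u$, then $\square_{\mathsf u^s}(g)=\|g\|_{U^s(G)}^{2^s}$.

Let $\Delta_yg(x)=g(x)\overline{g(x+y)}$. Let $\tilde\sigma$ be the law of the difference of two independent samples from $\sigma$. Then
$$\square_{\sigma,\boldsymbol\rho}(g)=\mathbb E_{y\sim\tilde\sigma}\,\square_{\boldsymbol\rho}(\Delta_yg),\qquad \square_\sigma(g)=\sum_\theta|\hat\sigma(\theta)|^2|\hat g(\theta)|^2,\qquad \square_{\mathsf u^2}(g)=\sum_\theta|\hat g(\theta)|^4.\tag{3}$$

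Suppose that each $b_j(x,h_1,\dots,h_d)$ is 1-bounded and independent of $h_j$. Then
$$\Big|\mathbb E_x\mathbb E_{h_j\sim\sigma_j}\,g\Big(x+\sum_jh_j\Big)\prod_jb_j\Big|^{2^d}\le\square_{\boldsymbol\sigma}(g).\tag{4}$$
This standard inequality follows from $d$ applications of Cauchy–Schwarz. The $j$-th application removes $b_j$ and doubles $h_j$.

The next lemma is our form of the iterated van der Corput inequality of [3].

**Lemma 7.** *Let $u_1,\dots,u_d$ be 1-bounded functions on $G$. Let $\varepsilon_j$ be the probability that $u_j(x+h)\ne u_j(x)$, for $x\sim\mathsf u$ and $h\sim\sigma_j$. Then for any $g$,*
$$\Big|\mathbb E_x\,g(x)\prod_ju_j(x)\Big|\le\square_{\boldsymbol\sigma}(g)^{1/2^d}+2\big(\mathbb E_x|g(x)|^2\big)^{1/2}\Big(\sum_j\varepsilon_j\Big)^{1/2}.$$

*Proof.* Replace $x$ by $x+\sum_ih_i$ and average over $h_i\sim\sigma_i$. Then delete $h_j$ from the argument of $u_j$, for every $j$. This changes the product only on an event of probability at most $\sum_j\varepsilon_j$, and Cauchy–Schwarz bounds the resulting error. Apply (4) to what remains. ∎

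We next prove a concatenation inequality. Such inequalities originate with Tao–Ziegler [23] and Peluse–Prendiville [21]. The argument below follows ideas of Kuca [14] and Kravitz–Kuca–Leng [13]. We write $\mathbf E$ for expectation over a random tuple of measures, whose entries may be dependent.

**Lemma 8.** *Let $(\sigma,\boldsymbol\rho)$ be a random tuple, with $\boldsymbol\rho$ of length $d\ge0$. Let $(\sigma',\boldsymbol\rho')$ be an independent copy. For 1-bounded $g$,*
$$\big(\mathbf E\,\square_{\sigma,\boldsymbol\rho}(g)\big)^{2\cdot4^d}\le\mathbf E\,\square_{\sigma*\sigma',\boldsymbol\rho,\boldsymbol\rho'}(g).$$

*Proof.* Put
$$D_y(x)=\mathbb E_{h_j^0,h_j^1\sim\rho_j}\prod_{\omega\ne0}\mathcal C^{|\omega|}\Delta_yg\Big(x+\sum_j(h_j^{\omega_j}-h_j^0)\Big),$$
and define $D'_y$ in the same way from $\boldsymbol\rho'$, with variables $v_j^0,v_j^1$. By (3),
$$\mathbf E\,\square_{\sigma,\boldsymbol\rho}(g)=\mathbb E_x\,g(x)\,\mathbf E\,\mathbb E_{y\sim\tilde\sigma}\,\overline{g(x+y)}D_y(x).$$
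By Cauchy–Schwarz in $x$, the square of this is at most
$$\mathbf E\ \mathbb E_{y\sim\tilde\sigma,\,y'\sim\tilde\sigma'}\ \mathbb E_x\,(\Delta_{y-y'}g)(x+y')\,D_y(x)\overline{D'_{y'}(x)}.$$
The law of $y-y'$ is $\widetilde{\sigma*\sigma'}$. For $d=0$ this finishes the proof.

For $d\ge1$, expand $D_y$ and $D'_{y'}$, and replace $x$ by $x+\sum_jh_j^0+\sum_jv_j^0$. Each factor coming from $D_y$ or $D'_{y'}$ is now independent of at least one of the $2d$ variables $h_j^0,v_j^0$. Fix the variables $h_j^1,v_j^1$ and apply (4). This bounds the average over $x$ in the last display by $\square_{\boldsymbol\rho,\boldsymbol\rho'}(\Delta_{y-y'}g)^{1/4^d}$ in modulus. Jensen's inequality and (3) complete the proof. ∎

**Proposition 9.** *Let $d\ge1$, and let $\kappa\ge2$ be a power of two. There are $s\ge2$ and $c\in(0,1]$, depending only on $d$ and $\kappa$, with the following property. If a random tuple $\boldsymbol\sigma=(\sigma_1,\dots,\sigma_d)$ satisfies*
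$$\sum_{\theta\in\hat G}\big(\mathbf E|\hat\sigma_j(\theta)|^2\big)^\kappa\le K\qquad(1\le j\le d),\tag{5}$$
*then $\mathbf E\,\square_{\boldsymbol\sigma}(g)\le K\,\square_{\mathsf u^s}(g)^c$ for every 1-bounded $g$.*

*Proof.* We use induction on $d$. The term $\theta=0$ shows that $K\ge1$. Write $\boldsymbol\sigma=(\sigma_1,\boldsymbol\rho)$ and $\delta=\mathbf E\,\square_{\boldsymbol\sigma}(g)$. Take independent copies $(\sigma_1^{(i)},\boldsymbol\rho^{(i)})$ for $1\le i\le\kappa$, and put
$$\nu=\sigma_1^{(1)}*\dots*\sigma_1^{(\kappa)},\qquad\boldsymbol\pi=(\boldsymbol\rho^{(1)},\dots,\boldsymbol\rho^{(\kappa)}).$$
Applying Lemma 8 a total of $\log_2\kappa$ times gives $\delta^C\le\mathbf E\,\square_{\nu,\boldsymbol\pi}(g)$, where $C=C(d,\kappa)\ge\kappa$.

Let $\Delta_{\mathbf y}$ be the iterated difference, with one shift drawn from each $\tilde\pi_j$. By (3),
$$\square_{\nu,\boldsymbol\pi}(g)=\mathbb E_{\mathbf y}\sum_\theta|\hat\nu(\theta)|^2\,|\widehat{\Delta_{\mathbf y}g}(\theta)|^2.$$
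Independence and (5) give $\mathbf E\sum_\theta|\hat\nu|^4\le\mathbf E\sum_\theta|\hat\nu|^2\le K$. So Cauchy–Schwarz gives
$$\delta^{2C}\le K\ \mathbf E\,\square_{\mathsf u^2,\boldsymbol\pi}(g).$$
If $d=1$, then $\boldsymbol\pi$ is empty and we are done.

Otherwise let $s',c'$ be the constants for $d-1$. Let $\boldsymbol\pi'$ be any random tuple independent of $\boldsymbol\rho^{(i)}$. Apply the induction hypothesis to the iterated differences of $g$ along $\boldsymbol\pi'$. With (3) and Jensen's inequality this gives
$$\mathbf E\,\square_{\boldsymbol\rho^{(i)},\boldsymbol\pi'}(g)\le K\big(\mathbf E\,\square_{\mathsf u^{s'},\boldsymbol\pi'}(g)\big)^{c'}.$$
Use this for $i=1,\dots,\kappa$ in turn. We obtain $\delta^{2C}\le K^{\kappa+1}\square_{\mathsf u^{s}}(g)^{(c')^\kappa}$ with $s=2+\kappa s'$. Since $2C\ge\kappa+1$, the result follows. ∎

## 4. The digit-preserving shifts are well spread

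In this section we fix a base $q$ and put $\varepsilon=\eta/2$. Let $J\subset[0,\ell)$ satisfy, for some $W\ge0$,
$$\#\{j\in[0,\ell)\setminus J:\operatorname{dep}(j)\le y\}\le\varepsilon y+W\qquad\text{for all }y\ge0.\tag{6}$$
Let $\sigma$ be the uniform measure on $\mathcal D_J$. Let $X$ be an integer with $N^\eta\le X\le N^{1-\eta}$, and put $Y=N/X$ and $P=\lceil3Y\rceil$.

Define a random measure on $\mathbb Z$ as follows. Choose an integer $a\in(X,2X]$ uniformly. Then choose $(z,z')$ uniformly among the pairs in $\mathcal D_J^2$ with $z\equiv z'\pmod a$. Let $\sigma^{a,z'}$ be the conditional law of $(z-z')/a$ given $a$ and $z'$. By construction,
$$ah\in\mathcal D_J-\mathcal D_J\quad\text{for every }h\in\operatorname{supp}\sigma^{a,z'}.\tag{7}$$

**Proposition 10.** *Let $\phi(\theta)=\mathbf E\,|\widehat{\sigma^{a,z'}}(\theta)|^2$. Then*
$$\sum_{\theta\in P^{-1}\mathbb Z/\mathbb Z}\phi(\theta)^\kappa\ll q^{2\kappa W}.$$

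*Proof.* For $M,Z\ge1$, define the major arcs
$$\mathfrak M_M(Z)=\{\xi\in\mathbb T:\|\xi-b/r\|\le Z/M\text{ for some integers } b \text{ and } 1\le r\le Z\}.$$
Partition $\mathbb T$ into $N$ arcs $\mathfrak a$ of length $1/N$. Let $M_{\mathfrak a}$ be the maximum of $|\hat\sigma|^2$ on the closure of $\mathfrak a$, attained at $\xi_{\mathfrak a}$.

*Step 1: reduction to a count.* Given $a$, let $\pi_c$ be the $\sigma$-measure of the class $c\bmod a$. Then $z'$ lies in this class with probability $\pi_c^2/\sum_{c'}\pi_{c'}^2\le a\pi_c^2$. So the expectation of $|\widehat{\sigma^{a,z'}}(\theta)|^2$ given $a$ is at most
$$a\sum_{c\bmod a}\Big|\sum_{z\equiv c\ (a)}\sigma(z)e(z\theta/a)\Big|^2=\sum_{\xi\in\mathbb T:\ a\xi=\theta}|\hat\sigma(\xi)|^2,$$
by Parseval's identity modulo $a$. The solutions $\xi$ are $1/a$ apart, so each arc $\mathfrak a$ contains at most one. Hence
$$\phi(\theta)\le\sum_{\mathfrak a}p_{\mathfrak a}M_{\mathfrak a},\qquad p_{\mathfrak a}=\frac1X\#\{a\in(X,2X]:a\xi=\theta\text{ for some }\xi\in\mathfrak a\}.\tag{8}$$

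*Step 2: two large sieve bounds.* We claim that
$$\sum_{\mathfrak a}M_{\mathfrak a}\ll q^WN^\varepsilon,\qquad\sum_{\mathfrak a\subset\mathfrak M_N(Z)}M_{\mathfrak a}\ll q^{2W}Z^{3\varepsilon}\quad(1\le Z\le N^{1/4}).\tag{9}$$
The second is a hybrid bound of the kind used by Maynard [19].

Let $V=[u,u+y)$ be an initial or final segment of $[0,\ell)$. Let $\sigma_V$ be uniform on $q^{-u}\mathcal D_{J\cap V}\subset[0,q^y)$. If each arc of length $q^{-y}$ contains $O(1)$ of the points $\xi_i$, then (2) and (6) give
$$\sum_i|\hat\sigma_V(\xi_i)|^2\ll q^{|V\setminus J|}\le q^{\varepsilon y+W}.\tag{10}$$
Taking $V=[0,\ell)$ proves the first bound in (9).

For the second, put $y=\lfloor\log_qZ\rfloor$, $V_0=[0,2y)$ and $V_1=[\ell-y,\ell)$. These segments are disjoint. The digits are independent under $\sigma$, so
$$|\hat\sigma(\xi)|\le|\hat\sigma_{V_0}(\xi)|\,|\hat\sigma_{V_1}(q^{\ell-y}\xi)|.$$

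Fix a reduced fraction $b/r$ with $r\le Z$, and consider the points $\xi_{\mathfrak a}$ within $Z/N$ of it. Since $q^{\ell-y}\asymp N/Z$, each arc of length $q^{-y}$ contains $O(1)$ of the points $q^{\ell-y}\xi_{\mathfrak a}$. By (10), the sum of $|\hat\sigma_{V_1}|^2$ over these points is $O(q^WZ^\varepsilon)$.

For each such fraction, now choose a point within $Z/N$ of it that maximises $|\hat\sigma_{V_0}|$. The fractions are $Z^{-2}$-separated, and $Z/N\le Z^{-2}\asymp q^{-2y}$. By (10), the sum of $|\hat\sigma_{V_0}|^2$ over the chosen points is $O(q^WZ^{2\varepsilon})$. Multiplying the two bounds proves (9).

*Step 3: frequently hit arcs are major.* We claim that if $p=p_{\mathfrak a}\ge16N^{-\eta}$, then
$$\mathfrak a\subset\mathfrak M_N(32/p)\qquad\text{and}\qquad\theta\in\mathfrak M_Y(64/p).\tag{11}$$

Fix $\xi\in\mathfrak a$. For at least $pX\ge16$ integers $a\in(X,2X]$, the point $a\xi$ lies in the arc centred at $\theta$ of length $\rho=4/Y\le p/4$. Two of these integers differ by some $r$ with $1\le r\le2/p$. Thus $\gamma=\|r\xi\|\le\rho$.

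Suppose $\gamma>0$. As $a$ runs through one class modulo $r$ in $(X,2X]$, the points $a\xi$ lift to a real progression with step $\pm\gamma$ and diameter at most $\gamma X/r$. This progression meets at most $\gamma X/r+2$ lifts of the arc, each in at most $2\rho/\gamma$ points. Summing over the $r$ classes gives
$$pX\le2\rho X+4\rho r/\gamma.$$
Therefore $\gamma/r\le8\rho/(pX)=32/(pN)$. This also holds if $\gamma=0$, so $\xi\in\mathfrak M_N(32/p)$. Choosing $\xi\in\mathfrak a$ with $a\xi=\theta$ for some $a\le2X$ gives the second part of (11).

*Step 4: conclusion.* Let $1\le Z\le N^\eta$ and $\theta\notin\mathfrak M_Y(Z)$. By (9), the arcs with $p_{\mathfrak a}<16N^{-\eta}$ contribute $O(q^WN^{-\eta/2})$ to (8).

By (11), all other arcs have $p_{\mathfrak a}<64/Z$. Group them dyadically. By (9) and (11), those with $p<p_{\mathfrak a}\le2p$ contribute $O(q^{2W}p^{1-3\varepsilon})=O(q^{2W}p^{1/2})$. Summing gives
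$$\phi(\theta)\ll q^{2W}Z^{-1/2}\qquad(\theta\notin\mathfrak M_Y(Z),\ 1\le Z\le N^\eta).$$

The set $\mathfrak M_Y(2Z)$ contains $O(Z^3)$ points of $P^{-1}\mathbb Z/\mathbb Z$, and $\phi\le1$ everywhere. Hence
$$\sum_\theta\phi(\theta)^\kappa\ll q^{2\kappa W}\Big(1+\sum_{Z=1,2,4,\dots}Z^{3-\kappa/2}+PN^{-\eta\kappa/2}\Big)\ll q^{2\kappa W},$$
because $\kappa>6$ and $\eta\kappa=2$. ∎

## 5. Type II sums

**Proposition 11.** *There are $C,s,c>0$, depending only on $k$, $t$ and the bases, with the following property. Let $X,Y,P$ be as in Section 4, and let $\beta$ be 1-bounded and supported in $[1,Y]$. For every $f\in\mathcal F$ and every integer $w\ge1$,*
$$\frac1N\sum_{X<a\le2X}\Big|\sum_b\beta(b)f(ab)\Big|\ll L2^{-w/4}+N^{-\eta/2}+C^w\|\beta\|_{U^s(\mathbb Z/P\mathbb Z)}^c.$$

*Proof.* Write $f=F_1\cdots F_d$ with $d=t\binom mk$. Each factor is $1_{[1,x]}$ times a 1-bounded function of the digits in one set $S_I$, in one base. To this factor attach the set
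$$J=\{j\in[0,\ell-w):|j-u|>w\text{ for all }u\in S_I\}.$$

We check (6) with $W=8mw$. At most $8mw$ positions have depth below $4mw$. Any other position $j\notin J$ is within $w$ of some $u\in S_I$. Then $\operatorname{dep}(u)/\operatorname{dep}(j)$ is within $1/(4m)$ of $1$, so the levels of $j$ and $u$ differ by at most one. Thus $j$ has one of at most $3k$ colours.

The depths in $[2^v,2^{v+1})$ of a given colour lie in an interval of length at most $2^{v+1}/m$. When $2^{v+1}\ge m$, this interval contains at most $2^{v+2}/m$ integers. Each depth belongs to at most two positions. So each colour has at most $16y/m$ positions with depth in $[4mw,y]$. Since $48k/m=\varepsilon$, condition (6) holds.

Choose $a\in(X,2X]$ uniformly. Using this same $a$ for every factor $F_i$, construct the random measure of Section 4 from the set $J$ attached to $F_i$. Let $\sigma_i$ be its image in $G=\mathbb Z/P\mathbb Z$. By Proposition 10, the tuple $\boldsymbol\sigma$ satisfies (5) with $K\ll C^w$, where $C=(\max_iq_i)^{16\kappa m}$.

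The functions $\beta$ and $u_i(b)=F_i(ab)$ are supported in $[1,Y]$, so we may regard them as functions on $G$. Let $E_i$ be the exceptional set given by Lemma 6 for $F_i$. By (7), the probabilities in Lemma 7 satisfy
$$\varepsilon_i\le P^{-1}\#\{b\in\mathbb Z:ab\in E_i\}.$$
By Cauchy–Schwarz and the divisor bound,
$$\mathbf E\,\varepsilon_i\ll\frac1N\Big(X+\sum_{0\ne n\in E_i}\tau(|n|)\Big)\ll N^{-\eta}+L^22^{-w/2}.$$

Apply Lemma 7 with $g=\beta$ and take expectations. By Jensen's inequality, the left side of the proposition is
$$\ll\big(\mathbf E\,\square_{\boldsymbol\sigma}(\beta)\big)^{1/2^d}+N^{-\eta/2}+L2^{-w/4}.$$
Proposition 9 finishes the proof. ∎

**Corollary 12.** *If $|\alpha(a)|\le L\tau(a)$ for $a\le N$, then for every $A$, uniformly in $f\in\mathcal F$,*
$$\sum_{a>U}\sum_{b>U}\alpha(a)\mu(b)f(ab)\ll NL^{-A}.$$

*Proof.* Split the sum into $O(L)$ ranges $X<a\le2X$, with $X=2^jU<N/U$. In each range take $\beta=\mu1_{[1,Y]}-\mu1_{[1,U]}$.

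Since $P>2Y$, a congruence $n_1+n_2\equiv n_3+n_4\pmod P$ with all $n_i\in[1,Y]$ is an equality. So parallelepipeds in $G$ with vertices in $[1,Y]$ lift to parallelepipeds in $\mathbb Z$. Theorem L and the triangle inequality therefore give $\|\beta\|_{U^s(G)}\ll L^{-A'}$ for every $A'$.

Put $\Sigma_a=\sum_b\beta(b)f(ab)$. In Proposition 11 take $w=\lceil C_1\log L\rceil$, choosing first $C_1$ and then $A'$ large. We get $\sum_a|\Sigma_a|\ll NL^{-2A-7}$. As $|\Sigma_a|\le Y$, Cauchy–Schwarz gives
$$\sum_{X<a\le2X}|\alpha(a)\Sigma_a|\ll(XL^5)^{1/2}(YNL^{-2A-7})^{1/2}=NL^{-A-1}.$$
Summing over the ranges proves the claim. ∎

## 6. Type I sums

**Proposition 13.** *For every $A$ there is $B_0(A)$ with the following property. Let $R\ge L^{B_0(A)}$ and*
$$g(n)=\sum_{R<r\le U^2}\gamma(r)c_r(n),\qquad \gamma(r)\ll L^3\tau(r)/r.$$
*Then $\sum_ng(n)f(n)\ll NL^{-A}$, uniformly in $f\in\mathcal F$.*

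*Proof.* From $|c_r(n)|\le(r,n)$ we get $|g(n)|\ll L^5\tau(n)^2$. Hence
$$\sum_{n\le N}|g(n)|^T\ll NL^{C_0},\tag{12}$$
where $C_0$ depends only on $T$.

*Choice of shifts.* Let $w=\lceil C_1\log L\rceil$, with $C_1$ chosen below. Let $v$ be least with $2^v\ge8mw$. In any base and for $0\le i\le k$, the level $vm+i$ has colour $i$ and contains $3w$ consecutive positions below $32mw$. Let $J_i$ be the middle $w$ of these positions. Then $J_i$ is at distance more than $w$ from all positions of other colours.

Every set of $k$ colours omits one of $0,\dots,k$. Grouping the factors of $f$ accordingly, we write $f=F_1\cdots F_d$ with $d=t(k+1)$, so that $2^d=T$. Each $F_j$ satisfies the hypothesis of Lemma 6 with one of the sets $J_i$, in one base.

Let $\sigma_j$ be uniform on the corresponding set $\mathcal D_{J_i}$. This set contains $0$ and has at least $2^w$ elements. All the sums $h_\omega=\sum_jh_j^{\omega_j}$ lie in $[0,H]$, where $H=d(\max_iq_i)^{32mw}=L^{O(C_1)}$.

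Apply Lemma 7 in $\mathbb Z/2N\mathbb Z$ to $g1_{[1,N]}$. Lemma 6 and (12) give
$$\frac1N\Big|\sum_ng(n)f(n)\Big|\ll\square_{\boldsymbol\sigma}(g1_{[1,N]})^{1/T}+L^{C_0+1}2^{-w/2}.\tag{13}$$
The box expression is an average of correlations
$$\frac1{2N}\sum_{n\in\mathcal I}\prod_\omega\mathcal C^{|\omega|}g(n+h_\omega),\tag{14}$$
where $\mathcal I$ is the interval on which all $n+h_\omega$ lie in $[1,N]$. Two of the $h_\omega$ coincide with probability at most $T^22^{-w}$. By (12) and Hölder's inequality, these cases contribute $O(L^{C_0}2^{-w})$.

*Distinct shifts.* Suppose the $h_\omega$ are distinct, and relabel them $h_1,\dots,h_T$. Put $\Pi=\prod_{i<j}|h_i-h_j|\le H^{T^2}$. For moduli $r_1,\dots,r_T$ with least common multiple $r$, let $\mathfrak m$ be the mean of $\prod_ic_{r_i}(n+h_i)$ over $n\bmod r$.

If $\mathfrak m\ne0$, then some sum $\sum_ib_i/r_i$ of reduced fractions is an integer. So each prime power exactly dividing $r$ divides at least two of the $r_i$. Thus $r_1\cdots r_T\ge r^2$.

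To bound $\mathfrak m$, fix $n$ and a prime $p$, and choose $i_0$ maximising $v_p(n+h_{i_0})$. For $i\ne i_0$ we have $v_p(n+h_i)\le v_p(h_i-h_{i_0})$. Consequently
$$\prod_i(r_i,n+h_i)\le\Pi\prod_{p^e\|r}\ \sum_{i=1}^T(p^e,n+h_i).$$
The mean of $(p^e,n)$ is at most $e+1$. By the Chinese remainder theorem,
$$|\mathfrak m|\le\Pi\prod_{p^e\|r}T(e+1)\le\Pi\,\tau(r)^T.$$

Now expand (14). There are at most $\tau(r)^T$ tuples with a given least common multiple $r$. So the complete periods contribute
$$\ll L^{3T}\,\Pi\sum_{r>R}\frac{\tau(r)^{3T}}{r^2}\ll L^{3T}H^{T^2}R^{-1/2}.$$
An incomplete period has at most $U^{2T}$ terms, each of size at most $r_1\cdots r_T$. After weighting by $\prod_i|\gamma(r_i)|$, the incomplete periods contribute $O(L^{4T}U^{4T}/N)=O(N^{-1/3})$, since $4T\eta=1/2$. Altogether,
$$\square_{\boldsymbol\sigma}(g1_{[1,N]})\ll L^{C_0}2^{-w}+L^{3T}H^{T^2}R^{-1/2}+N^{-1/3}.$$
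Insert this in (13). Choose $C_1$ large in terms of $A$, and then $B_0(A)$ large in terms of $C_1$. ∎

## 7. Proof of Theorem 5

Fix $A$ and $B\ge B_0(A+1)$, and put $R=L^B$. Call $g$ *negligible* if $\sum_ng(n)f(n)\ll NL^{-A-1}$ uniformly in $f\in\mathcal F$.

With subscripts denoting truncation, Vaughan's identities read
$$\mu=2\mu_{\le U}-1*\mu_{\le U}*\mu_{\le U}+(1*\mu_{>U})*\mu_{>U},$$
$$\Lambda=\Lambda_{\le U}+\log\cdot\,(1*\mu_{\le U})+1*(-\mu_{\le U}\log)-1*\mu_{\le U}*\Lambda_{\le U}+(1*\Lambda_{>U})*\mu_{>U}.$$
In each identity the first term is trivially negligible, and the last is negligible by Corollary 12.

The other terms involve functions $1*\lambda$, with $\lambda$ supported in $[1,U^2]$ and $|\lambda|\le L\tau$. Since $1_{d\mid n}=d^{-1}\sum_{r\mid d}c_r(n)$, we have
$$1*\lambda=\sum_{r\le U^2}\gamma_\lambda(r)c_r,\qquad\gamma_\lambda(r)=\sum_{d:\ r\mid d}\frac{\lambda(d)}d\ll\frac{L^3\tau(r)}r.$$
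By Proposition 13, the part with $r>R$ is negligible.

It remains to evaluate $\gamma_\lambda(r)$ for $r\le R$. The function
$$\sum_{d:\ r\mid d}\mu(d)d^{-z}=\frac{\mu(r)}{\zeta(z)}\prod_{p\mid r}(p^z-1)^{-1}$$
vanishes at $z=1$ and has derivative $\mu(r)/\varphi(r)$ there. By Siegel–Walfisz and partial summation, this series and its termwise derivative converge at $z=1$. Their tails beyond $U$ are $O(L^{-A'})$ for every $A'$, uniformly in $r\le R$. Hence
$$\gamma_{\mu_{\le U}}(r)\ll L^{-A'},\qquad\gamma_{-\mu_{\le U}\log}(r)=\frac{\mu(r)}{\varphi(r)}+O(L^{-A'}).$$
For $\psi=\mu_{\le U}$ or $\psi=\Lambda_{\le U}$, it follows that
$$\gamma_{\mu_{\le U}*\psi}(r)=\sum_d\frac{\psi(d)}d\,\gamma_{\mu_{\le U}}\Big(\frac r{(r,d)}\Big)\ll L^{1-A'}.$$

Take $A'=A+2B+2$ and use $|c_r|\le r$. We find that $1*\mu_{\le U}$, both functions $1*\mu_{\le U}*\psi$, and $1*(-\mu_{\le U}\log)-\Lambda_R$ are negligible.

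Finally, $\mathcal F$ is closed under multiplication by cutoffs $1_{[1,x]}$. So partial summation inserts the factor $\log$ in front of $1*\mu_{\le U}$ at a cost of $O(L)$. This proves (1), and with it Theorems 1, 4 and 5. ∎

## 8. Proof of Theorem 2

Lift $Q$ to an integer polynomial and apply Theorem 1 to $Q/2$. The terms $r=1,2$ of $\Lambda_{L^B}(n)$ add up to $1-(-1)^n$, which gives the main term. It therefore suffices to show that
$$\sum_{n\le N}(-1)^{Q(\mathbf d_2(n))}e(bn/r)\ll N\exp(-cL/\log L)\tag{15}$$
for squarefree $r$ with $3\le r\le L^B$ and $(b,r)=1$. We use an argument of Viola and Wigderson [25].

Let $v=\lfloor\frac12\log_2N\rfloor$. Apart from $O(N^{1/2})$ terms, the sum splits into blocks $[i2^v,(i+1)2^v)$. The mean over a block has modulus
$$\Big|\mathbb E_{x\in\{0,1\}^v}(-1)^{Q'(x)}\prod_{j<v}e(x_j2^jb/r)\Big|$$
for some $Q'$ of degree at most $k$. This is at most the $U^{k+1}(\mathbb F_2^v)$ norm of the summand. That norm is unchanged by removing $(-1)^{Q'}$, and it is multiplicative over the coordinates.

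Consider $x\mapsto e(\alpha x)$ on $\{0,1\}=\mathbb F_2$. Its $(k+1)$-fold multiplicative derivative is $1$ unless all shifts equal $1$. In that case it is $e(\pm2^k\alpha)$, with the sign determined by $x$. So the $2^{k+1}$-th power of its norm is $1-2^{-k}\sin^2(\pi2^k\alpha)$. The block mean is therefore at most
$$\prod_{j<v}\big(1-2^{-k}\sin^2(\pi2^{k+j}b/r)\big)^{1/2^{k+1}}.$$

Since $r$ has an odd prime factor, $\|2^jb/r\|\ge1/r$ for all $j$. Also $\|2\xi\|=2\|\xi\|$ whenever $\|\xi\|<1/4$. So among any $\lceil\log_2r\rceil$ consecutive values of $j$, one has $\|2^{k+j}b/r\|\ge1/4$. This proves (15). ∎

## 9. Proof of Theorem 3

The function $\theta n+\sum_i\alpha_is_{q_i}(n)$ is a sum of linear polynomials in the digits. By Theorem 1 we may replace $\Lambda$ by $\Lambda_{L^B}$. The first assertion then follows from Lemma 14 below. The second follows by taking $\alpha_i\in m_i^{-1}\mathbb Z$ and using orthogonality and partial summation.

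**Lemma 14.** *Under the hypotheses of Theorem 3 there is $c>0$ such that, uniformly in $\theta$,*
$$\Sigma:=\frac1N\sum_{n\le N}e\Big(\theta n+\sum_i\alpha_is_{q_i}(n)\Big)\ll N^{-c}.$$

*Proof.* If $(q_i-1)\alpha_i\in\mathbb Z$, then $e(\alpha_is_{q_i}(n))=e(\alpha_in)$. We absorb such terms into $\theta$, and so assume that there are none.

Choose a prime $p$ dividing one of the bases, and put $\nu_i=v_p(q_i)/\log q_i$. By multiplicative independence, the nonzero $\nu_i$ are distinct. Relabel so that $\nu_1>\nu:=\max(0,\nu_2,\dots,\nu_t)$, and write $q=q_1$, $\alpha=\alpha_1$.

*Reduction to one base.* Let $M=N^{1/(2t)}$, and let $M_i$ be the largest power of $q_i$ not exceeding $M$. Put
$$g_i(n)=e\big(\alpha_is_{q_i}(n\bmod M_i)\big),\qquad H=\lfloor M^{1-\delta}\rfloor,$$
with $\delta\in(0,1/2]$ chosen below. For $0\le h<H$, adding $h$ to $n$ changes $\lfloor n/M_i\rfloor$ for only $O(NH/M)$ values $n\le N$. So van der Corput's inequality gives
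$$|\Sigma|^2\ll\frac1H\sum_{0\le h<H}\Big|\frac1N\sum_{n\le N}\prod_i\Delta_hg_i(n)\Big|+M^{-\delta}.$$
The product has period at most $N^{1/2}$. We replace the inner average by the mean over a period, with error $O(N^{-1/2})$.

Let $M'=\operatorname{lcm}(M_2,\dots,M_t)$, with $M'=1$ if $t=1$, and let $M_0=(M_1,M')$. The function $\Delta_hg_1$ has period $M_1$, and the product of the other factors has period $M'$. Their common frequencies lie in $M_0^{-1}\mathbb Z/\mathbb Z$. Apply Parseval and Cauchy–Schwarz, and extend $h$ to all residues modulo $M_1$. This gives
$$|\Sigma|^4\ll M^\delta\,\mathbb E_{h\bmod M_1}\sum_{\zeta\in M_0^{-1}\mathbb Z/\mathbb Z}|\widehat{\Delta_hg_1}(\zeta)|^2+M^{-2\delta}.$$

We have $\mathbb E_h|\widehat{\Delta_hg_1}(\zeta)|^2=\sum_\xi|\hat g_1(\xi)|^2|\hat g_1(\xi+\zeta)|^2$. Let $a$ be a random residue modulo $M_1$ with probability distribution $|\hat g_1(a/M_1)|^2$. Then
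$$|\Sigma|^4\ll M^\delta\max_{a^*}\Pr\big(a\equiv a^*\ (\mathrm{mod}\ M_1/M_0)\big)+M^{-2\delta}.\tag{16}$$

Put $v=v_p(q)$. Since $v_p(M_1/M_0)\ge(\nu_1-\nu)\log M-O(1)$, we have $p^{vj}\mid M_1/M_0$ for some $j\gg\log M$. Let $\mathcal E_i$ be the event $a\equiv a^*\pmod{p^{vi}}$. It remains to bound $\Pr(\mathcal E_j)$.

*Revealing the digits of $a$.* Write $M_1=q^\lambda$ and $z_i=\alpha-a/q^i\in\mathbb T$. Then
$$|\hat g_1(a/M_1)|^2=\prod_{i=1}^\lambda K(z_i),\qquad K(z)=\Big|\frac1q\sum_{0\le d<q}e(dz)\Big|^2.$$
The point $z_i$ depends only on the lowest $i$ digits of $a$, and $\sum_{0\le d<q}K(z+d/q)=1$. So, if we reveal the digits from the lowest upwards, $K(z_i)$ is the conditional probability of the $i$-th digit. Moreover,
$$qz_i=z_{i-1}+(q-1)\alpha$$
is determined by the first $i-1$ digits.

The event $\mathcal E_i$ depends only on the first $i$ digits. Given the first $i-1$, at least one value of the $i$-th digit violates $\mathcal E_i$, because $p^{vi}\nmid q^{i-1}$.

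Put $\vartheta=\|(q-1)\alpha\|>0$, and condition on the first $i-1$ digits. There are two cases.

- Suppose $\|qz_i\|\ge\vartheta/2$. Every value of the $i$-th digit then has probability at least $\sin^2(\pi qz_i)/q^2\ge\vartheta^2/q^2$.
- Suppose $\|qz_i\|<\vartheta/2$. One value of the $i$-th digit gives $\|z_i\|=\|qz_i\|/q\le\min(\vartheta/2,1/(2q))$. This value has probability at least $4/\pi^2$. It forces $\|qz_{i+1}\|\ge\vartheta/2$, so the first case applies at the next step.

Since $\mathcal E_{i+1}\subset\mathcal E_i$, in either case $\mathcal E_{i+1}$ fails with conditional probability at least $c_1=4\vartheta^2/(\pi q)^2$. Hence
$$\Pr(\mathcal E_j)\le(1-c_1)^{\lfloor j/2\rfloor}\ll M^{-c_2}$$
for some $c_2\in(0,1]$ independent of $\delta$. Taking $\delta=c_2/2$ in (16) proves the lemma, and with it Theorem 3. ∎

## References

Background on the large sieve, Vaughan's identity and the Siegel–Walfisz theorem is in [7], and on Gowers norms in [8].

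1. J. Bourgain, *Möbius–Walsh correlation bounds and an estimate of Mauduit and Rivat*, J. Anal. Math. 119 (2013).
2. M. Drmota, C. Mauduit, J. Rivat, *Prime numbers in two bases*, Duke Math. J. 169 (2020), 1809–1876.
3. M. Drmota, C. Müllner, L. Spiegelhofer, *Primes as sums of Fibonacci numbers*, arXiv preprint (2021).
4. B. Green, *On (not) computing the Möbius function using bounded depth circuits*, Combin. Probab. Comput. 21 (2012).
5. G. Hanna, *Sur les occurrences des mots dans les nombres premiers*, Acta Arith. 178 (2017), 15–42.
6. J. Håstad, M. Goldmann, *On the power of small-depth threshold circuits*, Comput. Complexity 1 (1991).
7. H. Iwaniec, E. Kowalski, *Analytic Number Theory*, American Mathematical Society, 2004.
8. T. Tao, *Higher Order Fourier Analysis*, American Mathematical Society, 2012.
9. L. Matthiesen, J. Teräväinen, M. Wang, *Quantitative asymptotics for polynomial patterns in the primes*, arXiv:2405.12190.
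10. G. Kalai, M. Kumar, B. L. Volk, *Möbius-pseudorandomness for algebraic circuits*, arXiv:2611.21201.
11. D.-H. Kim, *On the joint distribution of $q$-additive functions in residue classes*, J. Number Theory 74 (1999).
12. J. Konieczny, *Möbius orthogonality for $q$-semimultiplicative sequences*, Monatsh. Math. 192 (2020).
13. N. Kravitz, B. Kuca, J. Leng, *Quantitative concatenation for polynomial box norms*, arXiv:2407.08636.
14. B. Kuca, *Multidimensional polynomial patterns over finite fields: bounds, counting estimates and Gowers norm control*, arXiv:2304.10793.
15. J. Leng, *Efficient equidistribution of nilsequences*, arXiv:2312.10772.
16. J. Leng, A. Sah, M. Sawhney, *Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm*, arXiv:2402.17994.
17. C. Mauduit, J. Rivat, *Sur un problème de Gelfond: la somme des chiffres des nombres premiers*, Ann. of Math. 171 (2010).
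18. C. Mauduit, J. Rivat, *Prime numbers along Rudin–Shapiro sequences*, J. Eur. Math. Soc. 17 (2015), 2595–2642.
19. J. Maynard, *Primes with restricted digits*, Invent. Math. 217 (2019).
20. C. Müllner, *Automatic sequences fulfill the Sarnak conjecture*, Duke Math. J. 166 (2017).
21. S. Peluse, S. Prendiville, *Quantitative bounds in the nonlinear Roth theorem*, Invent. Math. (2024).
22. L. Spiegelhofer, *The level of distribution of the Thue–Morse sequence*, Compos. Math. 156 (2020).
23. T. Tao, T. Ziegler, *Concatenation theorems for anti-Gowers-uniform functions and Host–Kra characteristic factors*, Discrete Anal. (2016).
24. J. Teräväinen, *Pointwise convergence of ergodic averages with Möbius weight*, arXiv:2401.03174.
25. E. Viola, A. Wigderson, *Norms, XOR lemmas, and lower bounds for polynomials and protocols*, Theory Comput. 4 (2008).
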